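\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[One-sided Fefferman--Stein inequalities]{Sharp Fefferman--Stein inequalities for one-sided maximal operators in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M^+$ and $\M^-$ be the forward and backward maximal operators over cubes in $\R^n$. We prove that $\M^+$ maps $L^p(\M^-w)$ to $L^p(w)$ for every weight $w$, every $p>1$ and every $n$. This follows from an endpoint $L\log L$ inequality, which remains true when the cube is replaced by any bounded open set that is star-shaped about the origin. The weak type $(1,1)$ inequality was recently found to fail for $n=3$, and we show that $L\log L$ is its best possible substitute for all $n\geq3$. We also find all convex cones for which the two-weight Muckenhoupt constant controls the weak type norm of the associated maximal operator. They are the cones in dimension at most two, the half-spaces and the whole space. The proofs do not use reverse H\"older inequalities, whose sharp one-dimensional form breaks down in the plane even for weights with constant one.
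\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Definitions and background}
By a weight we mean a non-negative, locally integrable function on $\R^n$. We write $w(E)=\int_Ew$, we denote averages by $\fint$, and $p'$ is the exponent conjugate to $p$. The one-sided maximal operators on $\R^n$ are
\[
\M^+f(x)=\sup_{h>0}\fint_{x+(0,h)^n}|f|,\qquad \M^-f(x)=\sup_{h>0}\fint_{x-(0,h)^n}|f|.
\]
They govern the averages in the multiparameter ergodic theorem. A weight belongs to $A_1^+$ if $\M^-w\leq Cw$ almost everywhere, and the least such $C$ is denoted by $[w]_{A_1^+}$.

On the line the weighted theory of these operators goes back to Sawyer \cite{S}; see also \cite{MOT}. One of its basic facts is the one-sided form of the Fefferman--Stein inequality \cite{FS},
\begin{equation}\label{eq.weakFS}
w(\{\M^+f>\lambda\})\leq\frac C\lambda\int|f|\,\M^-w,
\end{equation}
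which holds for every weight and yields, by interpolation,
\begin{equation}\label{eq.strongFS}
\int(\M^+f)^p\,w\leq C_p\int|f|^p\,\M^-w,\qquad 1<p<\infty.
\end{equation}
Another is self-improvement. Parissis and Rela \cite{PR} found its sharp form: if $[w]_{A_1^+}\leq\delta$ and $1<r<\delta/(\delta-1)$, then for every interval $I$ with right endpoint $x$,
\begin{equation}\label{eq.RHI}
\int_Iw^r\leq C(\delta,r)\,\M^-(w\ind_I)(x)^{r-1}\,w(I).
\end{equation}
They also point out that it is unclear whether any geometric setting supports a comparable one-sided theory in higher dimensions. That question is the starting point of this paper.

Most of what is known for $n\geq2$ concerns modified operators. Ombrosi \cite{O} treated a dyadic version of $\M^+$; see also \cite{Be}. Lerner and Ombrosi \cite{LO} and Berkovits \cite{B} obtained strong type bounds when the cube of integration is separated from the point $x$ by a lag, and a lag is also central to the parabolic theory of \cite{KS,KM}. For $\M^+$ itself, Forzani, Mart\'in-Reyes and Ombrosi \cite{FMO} proved that the two-weight Muckenhoupt condition characterizes the weak type $(p,p)$ in the plane for $1\leq p<\infty$. In particular \eqref{eq.weakFS} and \eqref{eq.strongFS} hold for $n=2$.

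The recent results for $n\geq3$ are negative. Wang \cite{W} showed that the two-weight characterization fails for all $n\geq3$ and $p>1$. He also reports that Ombrosi and Nazarov have answered in the negative both the Fefferman--Stein question at $p=1$ and the related weighted weak type $(1,1)$ question in $\R^3$. We know their work only through his account. This leaves open whether \eqref{eq.strongFS} survives for $n\geq3$, what should replace \eqref{eq.weakFS}, and whether some geometry other than the orthant behaves better. We answer these three questions, the last one within the class of convex cones.

\subsection{Description of the results}
A \emph{shape} is a non-empty bounded open set $K\subset\R^n$ such that $tK\subseteq K$ for $0<t<1$. The origin may lie on its boundary. We set
\[
\M_Kf(x)=\sup_{h>0}\fint_{x+hK}|f|,
\]
so that $K=(0,1)^n$ gives $\M_K=\M^+$ and $\M_{-K}=\M^-$. Our main result is the following.

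\begin{theorem}\label{t.main}
Let $K$ be a shape in $\R^n$. There is a constant $C$ such that, for every weight $w$, every measurable $f$ and every $\lambda>0$,
\begin{equation}\label{eq.LlogL}
\int_{\{\M_Kf>\lambda\}}\M_Kf\;w\leq C\int|f|\log\Big(e+\frac{|f|}{\lambda}\Big)\,\M_{-K}w.
\end{equation}
Moreover, for $1<p<\infty$,
\begin{equation}\label{eq.Lp}
\|\M_Kf\|_{L^p(w)}\leq C\,(p')^{1/p}\,\|f\|_{L^p(\M_{-K}w)}.
\end{equation}
If $K$ is convex, then $C$ depends only on $n$.
\end{theorem}

Thus \eqref{eq.strongFS} holds in every dimension, and $\|\M^+\|_{L^p(w)\to L^p(w)}\leq C_n(p'[w]_{A_1^+})^{1/p}$. The logarithm in \eqref{eq.LlogL} is already needed on the line with $w\equiv1$, so the loss of the weak type $(1,1)$ costs nothing at the level of strong type estimates. By Chebyshev's inequality, \eqref{eq.LlogL} also gives the substitute
\begin{equation}\label{eq.weakLlogL}
w(\{\M_Kf>1\})\leq C\int|f|\log(e+|f|)\,\M_{-K}w
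\end{equation}
for \eqref{eq.weakFS}. Our second theorem says exactly when this can be improved.

Let $\Gamma\subseteq\R^n$ be a non-empty open convex cone. Put $\Gamma_h=\{y\in\Gamma:|y|<h\}$ and $\M_\Gamma=\M_{\Gamma_1}$. For $1<p<\infty$ and weights $w,v$ with $v>0$, define
\[
[w,v]_{A_p(\Gamma)}=\sup_{z\in\R^n,\ h>0}\Big(\fint_{z-\Gamma_h}w\Big)\Big(\fint_{z+\Gamma_h}v^{1-p'}\Big)^{p-1},
\]
and let $[w,v]_{A_1(\Gamma)}$ be the least $C$ with $\M_{-\Gamma}w\leq Cv$ almost everywhere. When $\Gamma$ is the positive orthant, $\M_\Gamma$ is comparable to $\M^+$ and these are the usual one-sided Muckenhoupt constants.

\begin{theorem}\label{t.cones}
Let $1\leq p<\infty$. The inequality
\begin{equation}\label{eq.weakp}
w(\{\M_\Gamma f>\lambda\})\leq C\,\frac{[w,v]_{A_p(\Gamma)}}{\lambda^p}\int|f|^p\,v
\end{equation}
holds with a constant independent of $w,v,f,\lambda$ if and only if $n\leq2$, or $\Gamma$ is a half-space, or $\Gamma=\R^n$.

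For every other cone, \eqref{eq.weakLlogL} is optimal: if $\Phi\geq0$, $\Phi(0)=0$ and
\[
w(\{\M_\Gamma f>1\})\leq\int\Phi(|f|)\,\M_{-\Gamma}w\qquad\text{for all $f$ and $w$,}
\]
then $\Phi(t)\geq c\,t\log t$ for some $c>0$ and all large $t$.
\end{theorem}

The cases $n\leq2$ and $\Gamma=\R^n$, and the failure of \eqref{eq.weakp} for the orthant, are the known results described above. The half-space case is close to the parabolic weak type estimates of \cite{KM}. What is new is the failure for all remaining cones and the optimal logarithm. For $\M^+$ the logarithm cannot be improved even within $A_1^+$; see Proposition~\ref{p.cusp}.

Theorem~\ref{t.main} implies that, for every cone, the condition $A_1(\Gamma)$ gives $L^q$ bounds for all $q>1$. One might expect that $A_p(\Gamma)$ likewise gives $L^q$ bounds for all $q>p$. For curved cones this is false.

\begin{theorem}\label{t.circular}
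Let $n\geq7$ and $\Gamma=\{(x',x_n):x_n>|x'|\}$. Let $p>1$ and $p\leq q<p+\min(1,p-1)/(8n)$. Then the norm of $\M_\Gamma$ from $L^q(v)$ to $L^{q,\infty}(w)$ is not bounded by any function of an upper bound for $[w,v]_{A_p(\Gamma)}$.
\end{theorem}

Finally, Theorem~\ref{t.main} gives a maximal ergodic inequality for flows that need not preserve the measure. For two parameters, a weak type inequality in this setting is the application given in \cite{FMO}.

\begin{corollary}\label{c.flows}
Let $(\tau^t)_{t\in\R^n}$ be a measurable action of $\R^n$ by non-singular transformations on a standard $\sigma$-finite measure space $(X,\nu)$. Suppose that the averages $R_hf(x)=\fint_{(0,h)^n}f(\tau^tx)\,dt$ have norm at most $B$ on $L^1(\nu)$ for all $h>0$. Then $f^*=\sup_hR_h|f|$ satisfies
\[
\int_{\{f^*>\lambda\}}f^*\,d\nu\leq C_nB\int_X|f|\log\Big(e+\frac{|f|}\lambda\Big)\,d\nu,\qquad\lambda>0.
\]
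\end{corollary}

\begin{remark}
The proof of Theorem~\ref{t.main} estimates the adjoint of the linearized maximal operator. That exponential integrability of this adjoint leads to weighted $L\log L$ bounds is an idea of Carbery, Chang and Garnett \cite{CCG}. The new ingredient is Lemma~\ref{l.main}. Mass that lies close to the set $\{\M_{-K}w\leq t\}$ is either seen from that set at a larger scale, and is then controlled, or lies close to a part of that set which occupies little volume. An absorption argument in the manner of John and Str\"omberg \cite{St} turns this alternative into a Carleson condition.
\end{remark}

\begin{remark}
We do not characterize the weights for which $\M^+$ is bounded on $L^p(w)$. The dimension and the range of $q$ in Theorem~\ref{t.circular} are not claimed to be optimal.
\end{remark}

Section~\ref{s.aux} shows that \eqref{eq.RHI} has no analogue for $n\geq2$ and proves the lemma that we use in its place. Theorem~\ref{t.main} and Corollary~\ref{c.flows} are proved in Section~\ref{s.FS}. Section~\ref{s.geometry} contains the proofs of Theorems~\ref{t.cones} and~\ref{t.circular}. The letters $c,C$ denote positive constants that depend only on the shape or cone and, in Section~\ref{s.geometry}, on the exponents.

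\section{Auxiliary results}\label{s.aux}

\subsection{A flat weight that does not improve}
On the line, a weight with $[w]_{A_1^+}=1$ satisfies \eqref{eq.RHI} for every $r$. In the plane it may satisfy the analogous inequality for no $r$.

\begin{proposition}
Let $n\geq2$ and $w(x)=e^{x_1}(1+|x_2|)$. Then $[w]_{A_1^+}=1$. For every $r>1$ we have $w^r\notin A_1^+$, and \eqref{eq.RHI} fails for the cubes $I=(-h,0)^n$ and their vertex $x=0$ as $h\to\infty$.
\end{proposition}

\begin{proof}
Since $\tanh(h/2)\leq h/2$, we have $(1-e^{-h})(1+h/2)\leq h$. Hence
\[
\fint_{x-(0,h)^n}w\leq e^{x_1}\,\frac{1-e^{-h}}h\Big(1+|x_2|+\frac h2\Big)\leq w(x).
\]
For fixed $x$ and large $h$, the average of $w^r$ over $x-(0,h)^n$ is comparable to $h^{r-1}$. So $\M^-(w^r)\equiv\infty$. After division by $|I|$, the left side of \eqref{eq.RHI} is unbounded, while the right side is at most $C(\delta,r)$.
\end{proof}

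\subsection{Carleson sequences}
Dyadic cubes are half-open, and $\ell(Q)$ is the side length of $Q$. The next lemma is a standard form of the John--Nirenberg inequality.

\begin{lemma}\label{l.JN}
Let $\gamma_Q\geq0$ be indexed by the dyadic cubes and vanish outside finitely many generations. Suppose that $\sum_{Q\subseteq Q_0}\gamma_Q|Q|\leq\Lambda|Q_0|$ for every dyadic $Q_0$. Then $S=\sum_Q\gamma_Q\ind_Q$ satisfies
\[
|\{S>s\}|\leq2^{1-(s-1)/(2\Lambda)}\,|\{S>1\}|,\qquad s\geq1.
\]
\end{lemma}

\begin{proof}
For $s>0$ the set $\{S>s\}$ is the disjoint union of the maximal cubes $P$ with $\sum_{Q\supseteq P}\gamma_Q>s$. On such a cube, $S\leq s+\sum_{Q\subseteq P}\gamma_Q\ind_Q$. Chebyshev's inequality gives $|P\cap\{S>s+2\Lambda\}|\leq|P|/2$. Sum over $P$ and iterate.
\end{proof}

\subsection{The main lemma}
Fix a shape $K$. A dilation of $K$ does not change $\M_K$, so we may assume that
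\begin{equation}\label{eq.normal}
b+[-1,1]^n\subset K\subset(-R,R)^n
\end{equation}
for a point $b$ and an integer $R$. The constants below depend only on $n$ and $R$. Write
\[
A_hf(x)=\fint_{x+hK}f,\qquad A_h^*f(y)=\fint_{y-hK}f;
\]
these operators are adjoint to each other. For a dyadic cube $Q$, let $Q^*$ be the concentric cube with side $(2R+1)\ell(Q)$, and put $D=(2R+1)^n$. The cubes $Q^*$ of one generation have overlap $D$. If $Q\subseteq P$, then $Q^*\subseteq P^*$.

Let $\mathcal H\subset2^\Z$ be finite. Let $W_h$, $h\in\mathcal H$, be non-negative integrable functions, and put $W_h=0$ for $h\notin\mathcal H$. Define
\begin{equation}\label{eq.setup}
W=\sum_hW_h,\qquad V=\M_{-K}W,\qquad T=\sum_hA_h^*W_h.
\end{equation}
Each term of $T$ is at most $V$, but the number of terms is arbitrary. For $t>0$ and a dyadic cube $Q$ of side $h$, set
\[
F_t=\{V\leq t\},\qquad\gamma_Q^t=\frac1t\sup_{y\in Q\cap F_t}A_h^*W_h(y),
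\]
with $\gamma^t_Q=0$ if $Q$ misses $F_t$. Then $0\leq\gamma^t_Q\leq1$. Since $y-hK\subset Q^*$ for $y\in Q$, we also have
\begin{equation}\label{eq.gamma}
t\,\gamma^t_Q\,|Q|\leq\frac{W_{\ell(Q)}(Q^*)}{|K|}.
\end{equation}

\begin{lemma}\label{l.main}
There is $\Lambda_0=\Lambda_0(n,R)$ such that $\sum_{Q\subseteq Q_0}\gamma^t_Q|Q|\leq\Lambda_0|Q_0|$ for every $t>0$ and every dyadic cube $Q_0$.
\end{lemma}

\begin{proof}
Fix $t$ and let $\Lambda$ be the best constant in this inequality. It is finite, because $\Lambda\leq\#\mathcal H$. Fix an integer $m=m(n,R)$ with $2^m\geq2D(R+2)$. Given $Q_0$ of side $H$, divide it into $2^{mn}$ dyadic cubes $P$ of side $\delta=2^{-m}H$. The subcubes of $Q_0$ with side larger than $\delta$ contribute at most $m|Q_0|$ to the sum. Every other subcube lies in some $P$, and contributes nothing if $P$ misses $F_t$. We call a cube $P$ that meets $F_t$ \emph{seen} if
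\[
P^*\subset y-HK\quad\text{for some }y\in F_t,
\]
and \emph{hidden} otherwise.

If $P$ is seen, then $W(P^*)\leq t|K|H^n$. By \eqref{eq.gamma},
\[
\sum_{Q\subseteq P}\gamma^t_Q|Q|\leq\frac D{t|K|}\sum_hW_h(P^*)=\frac{D\,W(P^*)}{t|K|}\leq D|Q_0|.
\]
So the seen cubes contribute at most $2^{mn}D|Q_0|$ in total.

Let $Z$ be the union of the hidden cubes and let $s_0=(R+2)\delta$. We claim that
\begin{equation}\label{eq.thin}
Z\cap(Z+sb)=\emptyset\qquad\text{for }s_0\leq s\leq H.
\end{equation}
Suppose instead that $z$ lies in a hidden cube $P$ and that $z+sb\in Z$. Every hidden cube meets $F_t$, so there is $y\in F_t$ with $|y-z-sb|_\infty\leq\delta$. Every $x\in P^*$ satisfies $|x-z|_\infty\leq(R+1)\delta$, and therefore $|y-x-sb|_\infty\leq s_0\leq s$. It follows that
\[
y-x\in s\big(b+[-1,1]^n\big)\subset sK\subseteq HK.
\]
Thus $P$ is seen, a contradiction. This proves \eqref{eq.thin}.

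By \eqref{eq.thin}, the sets $Z+js_0b$ with $j\in\Z$ and $0\leq j\leq H/s_0$ are pairwise disjoint. They lie in $Q_0^*$, and there are more than $H/s_0$ of them. Hence
\[
|Z|\leq\frac{s_0}H\,D|Q_0|\leq\frac12|Q_0|.
\]
The hidden cubes therefore contribute at most $\Lambda|Z|\leq\Lambda|Q_0|/2$. Taking the supremum over $Q_0$ gives $\Lambda\leq m+2^{mn}D+\Lambda/2$, and the lemma follows.
\end{proof}

\section{The Fefferman--Stein inequality in all dimensions}\label{s.FS}

\subsection{Exponential integrability of the adjoint}
We keep the notation of \eqref{eq.setup}.

\begin{proposition}\label{p.exp}
There are $\alpha,C>0$, depending only on $n$ and $R$, such that
\[
\int_{\{T>sV\}}V\leq Ce^{-\alpha s}\int W,\qquad s\geq2.
\]
\end{proposition}

\begin{proof}
Put
\[
S_t=\sum_Q\gamma_Q^t\ind_Q,\qquad G=\sum_Q\frac{W_{\ell(Q)}(Q^*)}{|K|\,|Q|}\,\ind_Q.
\]
The function $G$ does not depend on $t$, and $\int G=D|K|^{-1}\int W$. By \eqref{eq.gamma} we have $tS_t\leq G$ everywhere. By the definition of $\gamma_Q^t$ we have $T\leq tS_t$ on $F_t$.

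On $\{T>sV\}$ we have $0<V<\infty$, because $T\leq\#\mathcal H\cdot V$. If $t/2<V\leq t$ and $T>sV$ at some point, then $S_t>s/2$ at that point. Lemmas~\ref{l.main} and~\ref{l.JN} now give
\begin{align*}
\int_{\{T>sV\}}V&\leq\sum_{t\in2^\Z}t\,|\{S_t>s/2\}|\leq Ce^{-\alpha s}\sum_{t\in2^\Z}t\,|\{S_t>1\}|\\
&\leq Ce^{-\alpha s}\sum_{t\in2^\Z}t\,|\{G>t\}|\leq2Ce^{-\alpha s}\int G.\qedhere
\end{align*}
\end{proof}

\subsection{The proof of Theorem~\ref{t.main}}
Let $f\geq0$ be bounded and let $\mathcal H\subset2^\Z$ be finite. Put $\M_{\mathcal H}f=\max_{h\in\mathcal H}A_hf$. Given a bounded measurable set $E$, split it into disjoint measurable sets $E_h$ with $\M_{\mathcal H}f=A_hf$ on $E_h$. Take $W_h=w\ind_{E_h}$ in \eqref{eq.setup}. Then $W=w\ind_E$ and $V\leq\M_{-K}w$, and
\[
\int_E\M_{\mathcal H}f\;w=\sum_h\int W_h\,A_hf=\int fT.
\]
The function $V$ is finite almost everywhere, since it is dominated by a multiple of the Hardy--Littlewood maximal function of $W$. Write $T=\rho V$, with $\rho=0$ where $V=0$. We have the pointwise bound
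\[
f\rho\leq Cf\log(e+f)+Ce^{\alpha\rho/2}\,\ind_{\{\rho>2\}}.
\]
Indeed, the first term suffices if $\rho\leq2$ or $f>e^{\alpha\rho/4}$, and the second suffices otherwise. Proposition~\ref{p.exp} gives $\int_{\{\rho>2\}}e^{\alpha\rho/2}V\leq C\int W$. Therefore
\[
\int_E\M_{\mathcal H}f\;w\leq C\int f\log(e+f)\,\M_{-K}w+C_1w(E),
\]
where $C_1=C_1(n,R)$.

Now take $E\subseteq\{\M_{\mathcal H}f>2C_1\}$. The last term is then at most half of the left side, which is finite, so it can be absorbed. By monotone convergence we may let $E$ exhaust this level set, let $\mathcal H$ increase to $2^\Z$, and drop the assumption that $f$ is bounded. With $\M'f=\sup_{h\in2^\Z}A_hf$ we obtain
\[
\int_{\{\M'f>2C_1\}}\M'f\;w\leq C\int f\log(e+f)\,\M_{-K}w.
\]
The sets $hK$ increase with $h$, so $\M_Kf\leq2^n\M'f$. Applying the last estimate to $2^{n+1}C_1|f|/\lambda$ proves \eqref{eq.LlogL}.

To prove \eqref{eq.Lp}, let $f\geq0$ and $f_\lambda=f\ind_{\{f>\lambda/2\}}$. On $\{\M_Kf>\lambda\}$ we have $\M_Kf_\lambda>\lambda/2$ and $\M_Kf\leq2\M_Kf_\lambda$. By \eqref{eq.LlogL},
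\begin{align*}
\int(\M_Kf)^pw&=(p-1)\int_0^\infty\lambda^{p-2}\int_{\{\M_Kf>\lambda\}}\M_Kf\;w\;d\lambda\\
&\leq C(p-1)\int f\,\M_{-K}w\int_0^{2f}\lambda^{p-2}\log\Big(e+\frac{2f}\lambda\Big)\,d\lambda\\
&\leq C\,2^{p}\,p'\int f^p\,\M_{-K}w.
\end{align*}
In the last step we used $(p-1)\int_0^1s^{p-2}\log(e+1/s)\,ds\leq2+1/(p-1)\leq2p'$.

Both inequalities are invariant under linear changes of variables. If $K$ is convex, John's theorem provides such a change after which $K$ contains a cube $b+[-1,1]^n$ and has diameter at most $4n^{3/2}$. Since $0\in\overline K$, we get \eqref{eq.normal} with $R=R(n)$. \qed

\subsection{Non-singular flows}
We use the transference method of Calder\'on \cite{C}.

\begin{proof}[Proof of Corollary~\ref{c.flows}]
Let $J(t,x)>0$ be a jointly measurable Radon--Nikodym derivative, so that
\[
\int_Xg(\tau^tx)J(t,x)\,d\nu(x)=\int_Xg\,d\nu\qquad\text{for }g\geq0.
\]
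Then $\int R_hg\,d\nu=\int g(x)\fint_{(0,h)^n}J(-s,x)\,ds\,d\nu(x)$. The hypothesis therefore gives $\fint_{(0,h)^n}J(-s,x)\,ds\leq B$ for almost every $x$, first for rational $h$ and then for all $h$. The cocycle identity $J(t-s,x)=J(-s,\tau^tx)J(t,x)$ holds almost everywhere. Hence, for almost every $x$, the function $J(\cdot,x)$ is an $A_1^+$ weight with constant at most $B$.

Let $f\geq0$ and $f^*_N=\sup_{h<N}R_hf$. Put $\phi(s)=s\ind_{\{s>\lambda\}}$ and $\psi(s)=s\log(e+s/\lambda)$. For $t\in(0,L)^n$ we have $f_N^*(\tau^tx)\leq\M^+g_x(t)$, where $g_x(t)=f(\tau^tx)\ind_{(0,L+N)^n}(t)$. Apply \eqref{eq.LlogL} to $g_x$ with the weight $J(\cdot,x)$ and integrate in $x$. This gives
\[
L^n\int_X\phi(f_N^*)\,d\nu\leq C_nB\,(L+N)^n\int_X\psi(f)\,d\nu.
\]
Let $L\to\infty$ and then $N\to\infty$.
\end{proof}

\section{The role of the geometry}\label{s.geometry}

\subsection{Half-spaces and planar cones}
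We first prove the sufficiency part of Theorem~\ref{t.cones}. For $\Gamma=\R^n$ it is classical \cite{FS,M}, and for a half-line it is contained in \cite{S}. One lemma covers the remaining cases, including the planar theorem of \cite{FMO}. The way we discard the set of large overlap is taken from \cite{O}.

Let $n\geq2$ and $a\in\Z^{n-1}$. For a dyadic cube $S\subset\R^{n-1}$ of side $\ell$ and for $\tau\in\R$, consider the boxes
\[
B(S,\tau)=S\times(\tau-2\ell,\tau],\qquad B^+(S,\tau)=(S+\ell a)\times(\tau,\tau+2\ell).
\]
Define $N_af(x)=\sup_{S\ni x'}\ell(S)^{-n}\int_{B^+(S,x_n)}|f|$.

\begin{lemma}\label{l.half}
Let $1\leq p<\infty$. Suppose that for all $S$, $\tau$ and $g\geq0$,
\begin{equation}\label{eq.box}
\Big(\ell(S)^{-n}\int_{B^+(S,\tau)}g\Big)^p\,w(B(S,\tau))\leq A\int g^p\,v.
\end{equation}
Then $w(\{N_af>\lambda\})\leq C(n,a,p)\,A\,\lambda^{-p}\int|f|^pv$.
\end{lemma}

\begin{proof}
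We may assume that $f\geq0$ is bounded with compact support and that only finitely many side lengths occur in $N_a$. The sets
\[
E_S=\Big\{\tau:\int_{B^+(S,\tau)}f>\lambda\ell(S)^n\Big\}
\]
are then bounded, and only finitely many are non-empty. Run through these cubes $S$ in order of decreasing size. As long as there are points $\tau'\in E_S$ for which $S\times\{\tau'\}$ is not covered by the boxes already selected, let $\tau$ be their supremum and select $B(S,\tau)$. For fixed $S$, successive values of $\tau$ decrease by at least $2\ell(S)$, so the process stops. It produces boxes $B_j=B(S_j,\tau_j)$, with $\ell_j=\ell(S_j)$, that cover $\{N_af>\lambda\}$. By continuity in $\tau$, there are sets $F_j\subseteq B^+(S_j,\tau_j)$ with $\int_{F_j}f=\lambda\ell_j^n$.

The lower halves $B_j^-=S_j\times(\tau_j-2\ell_j,\tau_j-\ell_j)$ are pairwise disjoint. To see this, let $B_k$ be selected after $B_j$, with $S_k\subseteq S_j$. Either $\tau_k\leq\tau_j-2\ell_j$, or else $\tau_k\geq\tau_j$ and $\ell_k\leq\ell_j/2$. In the first case $B_k^-$ lies below $B_j^-$, and in the second it lies above.

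If $\ell_k\leq\ell_j$ and $F_k$ meets $F_j$, then $B_k^-$ lies in a fixed dilate of $B_j$. Since $|B_k^-|=\ell_k^n$, disjointness gives a constant $C_0=C_0(n,a)$ with
\[
\int_{F_j}f\sum_{\ell_k\leq\ell_j}\ind_{F_k}\leq C_0\lambda\ell_j^n.
\]
Let $G_j$ be the subset of $F_j$ where $\sum_{\ell_k\leq\ell_j}\ind_{F_k}\leq2C_0$. Then $\int_{G_j}f\geq\lambda\ell_j^n/2$. Also $\sum_j\ind_{G_j}\leq2C_0$, as one sees at each point by considering an index $j$ with the largest $\ell_j$ among those for which $G_j$ contains the point. Apply \eqref{eq.box} with $g=f\ind_{G_j}$ and sum over $j$.
\end{proof}

If $\Gamma=\{y_n>0\}$, then $\M_\Gamma f\leq C\sum N_af$, where $a$ runs over $\{-1,0,1\}^{n-1}$.

If $n=2$ and $\Gamma$ is neither a half-plane nor $\R^2$, a linear change of variables reduces us to the positive quadrant. Consider the points $y\in x+\Gamma_h$ with $y_1-x_1\geq y_2-x_2$. Choose the dyadic number $\ell$ with $\ell\leq y_1-x_1<2\ell$, and the dyadic interval $S\ni x_1$ of length $\ell$. Then $y\in B^+(S,x_2)$ for $a=1$ or $a=2$. Summing the geometric series over $\ell<h$, we bound this half of $\M_\Gamma f$ by $C(N_1f+N_2f)$. The other half is symmetric.

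In both cases there are a point $z$ and $h\leq C\ell(S)$ such that $B(S,\tau)\subseteq z-\Gamma_h$ and $B^+(S,\tau)\subseteq z+\Gamma_h$, up to null sets. For $p>1$, H\"older's inequality gives \eqref{eq.box} with $A=C[w,v]_{A_p(\Gamma)}$. For $p=1$ the same conclusion holds, because $B(S,\tau)\subseteq y-\Gamma_{2h}$, up to a null set, for $y\in B^+(S,\tau)$. This proves \eqref{eq.weakp} for the cones listed in Theorem~\ref{t.cones}.

\subsection{All other cones}
Let $n\geq3$, and suppose that $\Gamma$ is neither a half-space nor $\R^n$. What we need from this assumption is that some lines cut $\Gamma$ in very short segments far from the vertex.

\begin{lemma}\label{l.short}
There are $u\in\overline\Gamma$ and a unit vector $\theta$, linearly independent, such that
\[
|z-u|\leq1\ \text{ and }\ z+s\theta\in\Gamma\quad\Longrightarrow\quad|s|\leq C|z-u|^{1/2}.
\]
\end{lemma}

\begin{proof}
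Suppose first that $\overline\Gamma$ contains a line $\R u$. There are linearly independent linear forms $l_1,l_2$ that are positive on $\Gamma$, and both vanish at $u$. Choose $\theta$ with $l_1(\theta)>0>l_2(\theta)$. If $z+s\theta\in\Gamma$, then $l_i(z-u)+sl_i(\theta)>0$ for $i=1,2$, so $|s|\leq C|z-u|$.

If $\overline\Gamma$ contains no line, we may rotate so that $\overline\Gamma\setminus\{0\}\subset\{x_n>0\}$. Choose $u=(u',1)\in\overline\Gamma$ with $r=|u'|$ maximal, so that $|x'|\leq rx_n$ on $\Gamma$. Since $n\geq3$, there is a unit vector $\theta=(\theta',0)$ with $\theta'\perp u'$. If $z+s\theta\in\Gamma$, then
\[
(r^2+s^2)^{1/2}=|u'+s\theta'|\leq r+C|z-u|,
\]
and the claim follows.
\end{proof}

Let $L(z)$ be the length of the interval $\{s:z+s\theta\in\Gamma\}$. The function $L$ is positively homogeneous of degree one, and $L(z+y)\geq L(z)$ for $y\in\overline\Gamma$. Fix $b$ such that $\Gamma$ contains the closed unit ball centered at $b$, and put $d(\varepsilon)=L(u+\varepsilon b)$. Then
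\[
d(\varepsilon)\geq2\varepsilon,\qquad d(2\varepsilon)=2L(u/2+\varepsilon b)\leq2d(\varepsilon),
\]
and Lemma~\ref{l.short} gives $d(\varepsilon)\leq C\varepsilon^{1/2}$ for small $\varepsilon$.

Fix a large $j_0=j_0(\Gamma)$, and let $h_j=2^{-j}$ for $j_0<j\leq j_0+N$. Let $\varepsilon_j$ be the least number in $2^\Z$ with $d(\varepsilon_j)\geq h_j^{n-1}$. Then
\[
h_j^{n-1}\leq d(\varepsilon_j)\leq2h_j^{n-1},\qquad ch_j^{2n-2}\leq\varepsilon_j\leq h_j^{n-1}.
\]
Put $z_j=h_j(u+\varepsilon_jb)$. Take any $\rho$ with $0<\rho\leq c2^{-2nN}$, where $c$ is so small that $4\rho\leq h_j\varepsilon_j$ for all $j$. If $|\xi|\leq2\rho$, both
\[
z_j+\xi-h_j(u+\varepsilon_jb/2)\quad\text{and}\quad h_j(u+2\varepsilon_jb)-(z_j+\xi)
\]
belong to $\Gamma$. Hence
\begin{equation}\label{eq.length}
\tfrac12h_j^n\leq L(z_j+\xi)\leq4h_j^n,\qquad|\xi|\leq2\rho.
\end{equation}
Lemma~\ref{l.short}, applied to $(z_j+\xi)/h_j$, shows that the intervals measured in \eqref{eq.length} lie in $[-h_j,h_j]$ if $j_0$ is large.

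Let $\Delta$ be the disc $\{\xi\perp\theta:|\xi|<\rho\}$ and let $\kappa$ be its $(n-1)$-dimensional measure. Define the parallel tubes
\[
U=\Delta+(-2,2)\theta,\qquad U_j=\Delta+(-1,1)\theta-z_j,
\]
and the functions
\[
f=\kappa^{-1}\ind_U,\qquad w=\kappa^{-1}\sum_j\ind_{U_j}.
\]
Thus $\int f=4$ and $\int w=2N$. Since $u\notin\R\theta$, the distance between $U$ and $U_j$ is at least $ch_j$ if $j_0$ is large. Integrating along lines parallel to $\theta$ and using \eqref{eq.length}, we find that
\begin{align}
\tfrac12h_j^n\leq\int_{x+\Gamma_{Ch_j}}f=\int_{x+\Gamma}f&\leq4h_j^n\qquad\text{for }x\in U_j,\label{eq.forward}\\
\kappa^{-1}|U_j\cap(y-\Gamma)|&\leq4h_j^n\qquad\text{for }y\in U.\label{eq.backward}
\end{align}
By \eqref{eq.forward}, $\M_\Gamma f\geq c_0$ on every $U_j$. For $y\in U$, the set $y-\Gamma_h$ can meet $U_j$ only if $h_j\leq Ch$. Summing \eqref{eq.backward} over these $j$ gives $\M_{-\Gamma}w\leq C$ on $U$. Here $c_0$ and $C$ do not depend on $N$ or $\rho$.

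We can now finish the proof of Theorem~\ref{t.cones}. Let $\Phi$ be as in its statement. Given a large $t$, choose $\rho$ so that $\kappa=2/(c_0t)$, and take the largest admissible $N$. Then $N\geq c\log t$. Testing with $t\ind_U=2f/c_0$ gives
\[
2N\leq C\Phi(t)|U|\leq C\,\Phi(t)/t.
\]
This proves the optimality statement, and it shows that \eqref{eq.weakp} fails for $p=1$.

Let $p>1$. Put $v=(f+\eta)^{1-p}$, where $\eta>0$ is so small that $\eta^{p-1}\|w\|_\infty\leq1$. Suppose that $z-\Gamma_h$ contains a point $x\in U_j$ and that $z+\Gamma_h$ contains a point $y\in U$. Then $h_j\leq Ch$, and convexity gives $z+\Gamma_h\subseteq x+\Gamma$ and $z-\Gamma_h\subseteq y-\Gamma_{2h}$. By \eqref{eq.forward} and the bound for $\M_{-\Gamma}w(y)$, both $\int_{z+\Gamma_h}f$ and $w(z-\Gamma_h)$ are at most $Ch^n$. If there are no such points, one of these two integrals vanishes. Together with the choice of $\eta$, this gives $[w,v]_{A_p(\Gamma)}\leq C$. On the other hand,
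\[
\int f^pv\leq\int f=4,\qquad w(\{\M_\Gamma f\geq c_0\})=2N.
\]
As $N$ is arbitrary, \eqref{eq.weakp} fails. \qed

\subsection{The logarithm for $A_1^+$ weights}
For the orthant, the tubes can be replaced by a cusp that carries an $A_1^+$ weight. This gives a quantitative form of the failure of the weighted weak type $(1,1)$.

\begin{proposition}\label{p.cusp}
Let $n\geq3$. For every large $t$ there are a weight $w$ with $[w]_{A_1^+}\leq5/2$ and a set $F$ with $0<w(F)<\infty$ such that
\[
w(\{\M^+(t\ind_F)>1\})\geq c\,t\log t\;w(F).
\]
\end{proposition}

\begin{proof}
Let $n=3$ and write $s=x_1+x_2$. Define $\varepsilon$ by $t=33\varepsilon^{-4}$. Put $w=1+|x_3|^{-4}$ on the cusp
\[
\Sigma=\{x_3<0,\ -|x_3|^3<s<-\varepsilon^3\},
\]
put $w=1+\varepsilon^{-4}$ on $\{s\geq-\varepsilon^3\}$, and put $w=1$ elsewhere.

If $x\in\Sigma$ or $s\geq-\varepsilon^3$, then $w\leq w(x)$ on every cube $x-(0,h)^3$. For any other $x$ we have $x_3\geq-\zeta$, where $\zeta=|s|^{1/3}$. The cube $x-(0,h)^3$ can then meet $\Sigma$ only at heights $-\zeta-r$ with $0<r<h$. At such a height the intersection lies in a right triangle with legs $(\zeta+r)^3-\zeta^3\leq3(\zeta+r)^2r$, and $w-1=(\zeta+r)^{-4}$ there. So the average of $w-1$ over the cube is at most $h^{-3}\int_0^h\frac92r^2\,dr=\frac32$. Hence $[w]_{A_1^+}\leq5/2$.

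Let $F=\{|x_1|<2,\ -2\varepsilon^3<s<-\varepsilon^3,\ 0<x_3<\varepsilon\}$, so that $t\,w(F)=132$. Consider the set
\[
E=\{|x_1|<1,\ -1<x_3<-2\varepsilon,\ -|x_3|^3<s<-|x_3|^3/2\}\subset\Sigma.
\]
For $x\in E$, the cube $x+(0,2|x_3|)^3$ contains all $y\in F$ with $0<y_1-x_1<|x_3|^3/4$. These points fill a set of measure $\varepsilon^4|x_3|^3/4$. Therefore $\M^+(t\ind_F)\geq t\varepsilon^4/32>1$ on $E$, while $w(E)\geq\log(1/(2\varepsilon))$.

For $n>3$, use the same weight with the sets $F\times(0,3)^{n-3}$ and $E\times(0,1)^{n-3}$.
\end{proof}

\subsection{Circular cones}
For a circular cone, the relation $y-x\in\Gamma$ can reproduce the incidences between points and lines. We use Elekes's grid \cite{E} and the standard quadratic lifting.

\begin{proof}[Proof of Theorem~\ref{t.circular}]
Let $k\geq2$ be an integer. Consider the $2k^3$ integer points $P=(i,j)$ with $1\leq i\leq k$ and $1\leq j\leq2k^2$. Consider also the $k^3$ lines $L=\{j=mi+l\}$, where $m,l$ are integers with $1\leq m\leq k$ and $1\leq l\leq k^2$. Each line contains $k$ of the points, and each point lies on at most $k$ of the lines. Let $\omega_P$ and $\nu_L$ be the unit vectors in the directions $(i,j,1)$ and $(m,-1,l)$. Then $\omega_P\cdot\nu_L=0$ if $P\in L$, and $|\omega_P\cdot\nu_L|\geq1/(6k^4)$ otherwise.

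Embed the symmetric $3\times3$ matrices, with the Hilbert--Schmidt norm, isometrically in $\R^{n-1}$. Put
\[
y_P=(\omega_P\otimes\omega_P,\,0),\qquad x_L=(-\nu_L\otimes\nu_L,\,-r),\qquad r^2=2+\frac1{36k^8}.
\]
We have $|\omega_P\otimes\omega_P+\nu_L\otimes\nu_L|^2=2+2(\omega_P\cdot\nu_L)^2$, and the points $y_P$ are $ck^{-4}$-separated. Let $B_P$ and $B_L$ be the balls centered at $y_P$ and $x_L$ with radius $ck^{-8}$, where $c$ is small, and let $\mu$ be their common volume. The balls $B_P$ are disjoint, and for $x\in B_L$ and $y\in B_P$,
\begin{equation}\label{eq.incidence}
1<|y-x|<3,\qquad y-x\in\Gamma\iff P\in L.
\end{equation}

Let $F=\bigcup_PB_P$ and $\beta=\min(k^{-1},k^{1-p})$. Define
\[
w=\frac\beta\mu\sum_L\ind_{B_L},\qquad v=\Big(\frac1\mu\ind_F+\eta\Big)^{1-p},
\]
where $\eta>0$ and $\eta^{p-1}\|w\|_\infty\leq1$. Suppose that $z-\Gamma_h$ meets $N_1\geq1$ of the balls $B_L$ and that $z+\Gamma_h$ meets $N_2\geq1$ of the balls $B_P$. By \eqref{eq.incidence}, $h\geq1/2$, and each of the corresponding points lies on each of the corresponding lines. Two distinct lines share at most one point. So either $N_1=1$ and $N_2\leq k$, or $N_2=1$ and $N_1\leq k$. In both cases $\beta N_1N_2^{p-1}\leq1$. It follows that $[w,v]_{A_p(\Gamma)}\leq C$, uniformly in $k$.

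By \eqref{eq.incidence}, $\M_\Gamma\ind_F\geq ck\mu$ on every $B_L$. Moreover $\int w=\beta k^3$, $v(F)\leq2k^3\mu^p$ and $k\mu\geq ck^{-8n}$. Therefore
\[
\frac{\|\M_\Gamma\ind_F\|^q_{L^{q,\infty}(w)}}{\|\ind_F\|_{L^q(v)}^q}\geq c\,\beta k^p\,(k\mu)^{q-p}\geq c\,k^{\min(1,p-1)-8n(q-p)},
\]
which tends to infinity with $k$.
\end{proof}

\end{document}
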